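\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\step}[1]{\medskip\noindent{\it #1}\par\nobreak}

\begin{document}

\title{The Quantum Border for Microwave Ionization of Hydrogen}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study three dimensional hydrogen in the dipole field $Fx_3\cos\omega t$, starting from an eigenstate with principal quantum number $n$ and fixed angular momentum. Let $\nu$ be the number of photons needed to ionize, and let $\kappa=F\omega^{-5/3}$. In the limit $n\to\infty$, with $\nu$ and $\kappa$ fixed and of any size, we derive the quantum Kepler map from the Schr\"odinger equation.

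We then prove, in this limit and on average over $n$, the photonic localization predicted by Casati, Chirikov, Guarneri and Shepelyansky. The classical atom ionizes in a number of orbits polynomial in $\nu$ for every $\kappa\ge1$, while the quantum atom survives for $\exp(c\nu/\kappa^2)$ orbits. Quantum ionization in polynomial time sets in at $F\approx\omega^{7/6}/n$, up to logarithmic factors in $\nu$. This is the predicted quantum border.
\end{abstract}

\section{Introduction}

Whether a periodic field eventually ionizes an atom is only part of the ionization problem. An experiment uses a finite pulse and measures the field strength at which ionization sets in. For highly excited hydrogen in a microwave field, where dozens of photons must be absorbed \cite{BK}, this threshold is beyond perturbation theory. Its first explanation was classical: the orbit becomes chaotic and the energy diffuses to the continuum \cite{LP}. Casati, Chirikov, Guarneri and Shepelyansky \cite{CCSG,CGS} predicted that this explanation fails when the field frequency exceeds the orbital frequency. Interference should stop the diffusion unless the field exceeds a \emph{quantum delocalization border}. Experiments support the prediction \cite{Ga,BCGS}. Its derivation has two heuristic steps: the Schr\"odinger equation is replaced by a quantized ``Kepler map'' \cite{CGS,GK}, and this map is treated by analogy with Anderson localization \cite{FGP}.

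The rigorous results known to us concern other regimes. Weak fields turn bound states into resonances \cite{Ya,GY}, and the general spectral theory is developed in \cite{MS}. For fields of any strength, Costin, Lebowitz and Stucchio \cite{CLS} proved eventual ionization of a one dimensional $\delta$-function atom, and \cite{CLT} treats the Coulomb potential with compactly supported forcing. These results give no threshold for a pulse of given length. Localization is known for kicked rotor models \cite{Bo,SW} and for some unitary operators with random phases \cite{HJS}, and the localization length of random band matrices has been found \cite{YY,Dr}. We know of no earlier derivation of such a model from the driven atom, and no proof of either side of the quantum border.

We consider, in atomic units and for $x\in\mathbb R^3$,
\begin{equation}\label{eq:S}
i\partial_t\psi=\big(H_{\rm at}+Fx_3\cos\omega t\big)\psi,\qquad H_{\rm at}=-\tfrac12\Delta-|x|^{-1},\qquad\psi(0)=\phi .
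\end{equation}
Here $\phi$ is the normalized eigenstate with quantum numbers $n,\ell,m$ and energy $E_n=-1/2n^2$. We parametrize the field by
\begin{equation}
\nu=|E_n|/\omega,\qquad \kappa=F\omega^{-5/3}>0 .
\end{equation}
The pulse lasts $\tau$ orbital periods $2\pi n^3$, rounded down to a whole number of field cycles. We let $n\to\infty$ with $\ell,m,\nu,\kappa,\tau$ fixed. The predicted border is $\kappa^2\approx\nu$, that is $F\approx\omega^{7/6}/n$.

\subsection{Outline of the strategy}

The electron exchanges energy with the field only in a zone around the nucleus which is much smaller than its orbit. We solve the Floquet equation approximately inside and outside this zone, in two different gauges, and match the solutions. In the limit, an electron which has absorbed $N<\nu$ photons travels around a loop, picks up a phase $\varphi_N$, and is scattered at the nucleus into the other channels. For $N>\nu$ it does not return. In physics this description goes back to \cite{CGS,GZ}.

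Equation \eqref{eq:S} contains no randomness, but the phases $\varphi_N$ are jointly equidistributed as $n$ varies. Averaging over one phase changes the transition probabilities exactly as removing a node changes a resistor network. It follows that the mean quantum conductance of $L$ channels is at most the classical one, which is of order $\kappa^2/L$. When this is small, a fractional moment argument gives exponential decay. When it is large, a martingale argument shows that the quantum network stays close to the classical one.

\subsection{Statement of results}

For a Borel set $B\subset\mathbb R$, let $P_n(B)$ be the probability that the number of absorbed photons, $(H_{\rm at}-E_n)/\omega$, lies in $B$ at the end of the pulse. Put
\[
\overline P(B)=\lim_{n_0\to\infty}\frac1{n_0}\sum_{\ell<n\le n_0}P_n(B),\qquad \overline P_{\rm ion}=\overline P\big((\nu,\infty)\big).
\]
Throughout, $\nu>1$ is transcendental. This excludes arithmetic relations between the phases. The limits we use exist by Theorem \ref{thm:map}.

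For comparison, fix a unit vector $\Omega$ with $\Omega_3\ne0$. For each $n$ take a Kepler ellipse with energy $E_n$, aphelion direction $\Omega$, and angular momentum bounded in $n$. Start a classical electron at a uniformly distributed instant of this orbit, and apply the same pulse, with collisions regularized as usual \cite{SS}. Let $P_n^{\rm cl}$ be the probability that its final energy is positive.

\begin{theorem}[Quantum border]\label{thm:main}
Fix $\ell,m$ and $\Omega$.
\begin{enumerate}
\item[(a)] There are absolute constants $C,c>0$ such that, for $\nu\ge1+\kappa^2$, $\tau\ge1$ and integers $R\ge1$,
\[
\overline P\big(\{\lambda:|\lambda|>R-\tfrac12\}\big)\le C\tau e^{-cR/(1+\kappa^2)},\qquad
\overline P_{\rm ion}\le C\tau e^{-c\nu/(1+\kappa^2)} .
\]
\item[(b)] $\overline P_{\rm ion}\to1$ as $\nu\to\infty$, uniformly for $\kappa^2\ge\nu\log^{12}\nu$ and $\tau\ge\nu^2$.
\item[(c)] $\liminf_nP^{\rm cl}_n\to1$ as $\nu\to\infty$, uniformly for $\kappa\ge1$ and $\tau\ge\nu^4$.
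\end{enumerate}
\end{theorem}

Take for instance $\tau=\nu^b$ with fixed $b\ge4$, and let $\nu\to\infty$. The classical atom ionizes for all $\kappa\ge1$. The quantum atom stays bound if $\kappa^2\le c_b\nu/\log\nu$, and ionizes if $\kappa^2\ge\nu\log^{12}\nu$.

The quantum statements rest on a limit theorem for \eqref{eq:S}. Define
\begin{equation}
L_N=\Big(\frac{\nu}{\nu-N}\Big)^{3/2},\qquad \varphi_N(n)=2\pi n\Big(\frac{\nu}{\nu-N}\Big)^{1/2}\qquad(N\in\mathbb Z,\ N<\nu),
\end{equation}
and $L_N=\infty$ for $N>\nu$. For $k\in\mathbb R$, let $S_{NN'}=i^{N-N'}J_{N-N'}(k)$, where $J_j$ is the Bessel function. This symmetric unitary matrix represents multiplication by $e^{ik\cos\theta}$ in the basis $e^{-iN\theta}$.

Given phases $\varphi_N$ with $e^{i\varphi_0}=1$ and an integer cutoff $M\ge1$, the \emph{quantum Kepler map} is the following evolution of functions $u_N(\tau,\sigma)$, where $N>-M$ and $0<\sigma<L_N$:
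\begin{subequations}\label{eq:map}
\begin{gather}
\partial_\tau u_N+\partial_\sigma u_N=0,\qquad u_N(0,\sigma)=\delta_{N0},\\
u_N(\tau,0)=\sum_{-M<N'<\nu}S_{NN'}\,e^{i\varphi_{N'}}u_{N'}(\tau,L_{N'}).
\end{gather}
\end{subequations}
It is solved by characteristics and defines a contraction semigroup on $\bigoplus L^2(0,L_N)$. We take $k=k_*\kappa\Omega_3$, where $k_*=\frac2{\sqrt3}(\frac92)^{1/3}\Gamma(\frac23)=2.58\ldots$, and set
\[
\Pi^M(B;\varphi)=\int_{S^2}|Y_{\ell m}(\Omega)|^2\sum_{N\in B,\ N>-M}\|u_N(\tau,\cdot)\|^2\,d\Omega .
\]

\begin{theorem}[Kepler map]\label{thm:map}
Let $\kappa,\tau>0$, and suppose that the boundary of $B$ contains no integer. Then
\[
\lim_{M\to\infty}\ \limsup_{n_0\to\infty}\ \frac1{n_0}\sum_{\ell<n\le n_0}\big|P_n(B)-\Pi^M(B;\varphi(n))\big|=0 .
\]
Moreover $\overline P(B)$ exists and equals $\lim_M\E\,\Pi^M(B;\varphi)$, where $\E$ is the mean over independent uniform phases $\varphi_N$, $N\ne0$.
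\end{theorem}

\begin{remark}
By Markov's inequality, (a) and (b) give corresponding statements for the individual states, outside a set of $n$ of small upper density. Part (a) bounds the lifetime from below. It does not assert that the atom stays bound forever.
\end{remark}

\subsection{Equivalent formulations}\label{sec:gauge}

Put $h=\omega^{1/3}$, so that $h\to0$ as $n\to\infty$. Measure lengths in units of $h^{-2}$ and times in units of $\omega^{-1}$, and write $x=r\Omega$. Then \eqref{eq:S} becomes
\[
i\partial_t\psi=(h^{-1}H+\kappa x_3\cos t)\psi,\qquad H=-\tfrac12h^2\Delta-1/r .
\]
The initial energy is $-h\nu$ and the photon number is $h^{-1}H+\nu$. The orbital period is $T=\pi n/\nu=2\pi(2h\nu)^{-3/2}$, and the pulse ends at $t_\tau=2\pi\lfloor\tau T/2\pi\rfloor$.

Write $D=-ih\nabla$, and define the Floquet operators
\[
K_0=-i\partial_t+h^{-1}H+\nu,\qquad K=K_0-\kappa\sin t\,D_3 .
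\]
Let $\mathcal E=e^{i\kappa x_3\sin t}$ and $(\cT f)(x)=f(x-\kappa h\cos t\,e_3)$. These lead to the length gauge and the Kramers--Henneberger frame:
\begin{subequations}\label{eq:gauges}
\begin{align}
\mathcal E^{-1}K\mathcal E&=K_0+\kappa\Omega_3\,r\cos t-\tfrac12\kappa^2h\sin^2t,\\
\cT^{-1}K\cT&=K_0+\kappa\Omega_3\,r^{-2}\cos t+O(hr^{-3})\qquad(r\ge\tfrac12).
\end{align}
\end{subequations}
The last error is a multiplication operator. Since $\mathcal E=1$ at $t=0$ and $t=t_\tau$, we may compute $P_n$ from the equation $K\psi=0$.

We shall also use the radial Kepler orbit of energy zero, $\varrho(\sigma)=(9/2)^{1/3}|\sigma|^{2/3}$. It is at radius $r$ at the times $\pm s(r)$, with velocity $\pm p(r)$. We have
\begin{equation}\label{eq:orbit}
s=\tfrac{\sqrt2}3r^{3/2},\qquad p=\sqrt{2/r},\qquad\ddot\varrho=-\varrho^{-2},\qquad\int_{\mathbb R}\dot\varrho(\sigma)\sin\sigma\,d\sigma=k_* .
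\end{equation}

\subsection{Organization of the paper}

Section \ref{sec:ion} deduces Theorem \ref{thm:main} from Theorem \ref{thm:map}, whose proof occupies Section \ref{sec:floquet}. Section \ref{sec:concl} describes what is left open. Three technical propositions are proved in the appendices.

\section{Ionization}\label{sec:ion}

We first express the solution of \eqref{eq:map} through a matrix Green's function, and then estimate this function on each side of the border. Theorem \ref{thm:map} is used only to transfer the conclusions to the atom. In this section $\one_B$ is the coordinate projection in $\ell^2$, and intervals of sites are intervals of integers.

\subsection{Solutions of the Kepler map}

For a finitely supported sequence with $|\zeta_N|\le1$, let $Z=\operatorname{diag}(\zeta_N)$ and
\[
G=(1-SZ)^{-1}S=S+SZS+\cdots,\qquad \Gamma=Z+ZGZ .
\]
These are rational in $\zeta$, and are defined for almost all phases even if some $|\zeta_N|=1$. The entry $G_{ab}$ is a sum over paths from $b$ to $a$, with a factor from $S$ for each jump and a factor $\zeta$ for each intermediate site. In $\Gamma$ the endpoints carry factors $\zeta$ as well. Identities obtained by splitting paths hold for small $\zeta$, and hence in general.

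If $Zx=0$ and $b=Gx$, then $b=S(x+Zb)$. Unitarity gives
\begin{equation}\label{eq:flux}
\sum_N(1-|\zeta_N|^2)|b_N|^2=\|x\|^2 .
\end{equation}
If $G'$ is obtained by setting $\zeta=0$ on a set $B$, and $Z_B=\one_BZ$, then
\begin{equation}\label{eq:res}
\one_BG=(1-AZ_B)^{-1}\one_BG',\qquad A=\one_BG'\one_B .
\end{equation}
Here $A$ is a contraction, by \eqref{eq:flux}. We also note a monotonicity property for independent uniform phases:
\begin{quote}
(M) If $\zeta=0$ on $B\cup\{0\}$, then $\E\|\one_BGe_0\|^2$ is nondecreasing in each of the remaining moduli $|\zeta_N|$.
\end{quote}
This is Parseval's identity for a bounded analytic function on a polydisc.

For $\Im z>0$, the transform $\hat u(z)=i\int_0^\infty e^{iz\tau}u(\tau)\,d\tau$ solves $(-i\partial_\sigma-z)\hat u=u(0)$. The boundary condition then gives
\begin{equation}\label{eq:uhat}
\hat u_N=b_Ne^{iz\sigma}+\delta_{N0}\frac{e^{iz\sigma}-1}{z},\qquad b=\frac{e^{iz}-1}{z}\,Ge_0=\frac{(e^{iz}-1)\,G^\circ e_0}{z\,(1-e^{iz}G^\circ_{00})} .
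\end{equation}
Here $\zeta_N=e^{i\varphi_N+izL_N}$ for $-M<N<\nu$, and $\zeta_N=0$ otherwise. The matrix $G^\circ$ is $G$ with $\zeta_0$ replaced by $0$, so $|G^\circ_{00}|\le1$.

\begin{lemma}\label{lem:pl}
For $\eta>0$ and $N>-M$, with $G^\circ$ evaluated at $z=i\eta$,
\[
(1-\eta)\,\E|G^\circ_{N0}|^2\le\int_0^\infty e^{-2\eta\tau}\,\E|u_N(\tau,0)|^2d\tau\le\frac1{2\eta}\E|G^\circ_{N0}|^2 .
\]
\end{lemma}
\begin{proof}
By Plancherel's theorem the middle term is $\frac1{2\pi}\int\E|b_N(\lambda+i\eta)|^2d\lambda$. The law of $G^\circ$ does not depend on $\lambda$, so we may hold it fixed while integrating. For $|g|\le1$, the function $(e^{iz}-1)/(z(1-ge^{iz}))$ is the transform of $g^{\lfloor\tau\rfloor}$. Finally, $\int_0^\infty e^{-2\eta\tau}|g|^{2\lfloor\tau\rfloor}d\tau$ lies between $1-\eta$ and $1/2\eta$.
\end{proof}

\subsection{Closing a channel}

Let $U$ be a symmetric unitary matrix on a countable set. Regard $W_{ab}=|U_{ab}|^2$ as conductances, with Dirichlet form
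\[
\cD(v)=\tfrac12\sum_{a,b}W_{ab}(v_a-v_b)^2\qquad(v\text{ real}).
\]
To \emph{close} a site $x$ is to feed its output back into it with a uniform random phase $\zeta$. The matrix on the remaining sites becomes
\begin{equation}\label{eq:close}
U'_{ab}=U_{ab}+\xi\,U_{ax}U_{xb},\qquad \xi=\zeta/(1-\zeta U_{xx}).
\end{equation}
It is symmetric and isometric, hence unitary. For finite $\Lambda$, write $G_\Lambda,\Gamma_\Lambda$ for $G,\Gamma$ when the $\zeta_N$ are independent and uniform on the unit circle for $N\in\Lambda$, and zero elsewhere. Closing the sites of $\Lambda$ in any order turns $S$ into the restriction of $G_\Lambda$ to $\Lambda^c$.

\begin{lemma}\label{lem:star}
$\E W'_{ab}=W_{ab}+W_{ax}W_{xb}/(1-W_{xx})$, and $\E\cD'(v)\le\cD(v)$.
\end{lemma}
\begin{proof}
If $W_{xx}=1$ the site is decoupled, and we read the last term as zero. Otherwise, expanding $\xi$ in powers of $\zeta$ gives $\E\xi=0$ and $\E|\xi|^2=1/(1-W_{xx})$. This proves the formula. The added conductances contribute $\min_c\sum_{a\ne x}W_{ax}(v_a-c)^2$ to the Dirichlet form. This is at most the contribution of the removed edges, which corresponds to $c=v_x$.
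\end{proof}

Thus one closed channel acts in the mean like B\"uttiker's voltage probe \cite{Bu}.

\subsection{Below the border}

\begin{proposition}\label{prop:loc}
Let $\zeta$ be finitely supported, with $\zeta_0=0$, fixed moduli less than $1$, and independent uniform phases. Then, with absolute constants and for all integers $R\ge1$,
\[
\sum_{|N|\ge R}(1-|\zeta_N|^2)\,\E|G_{N0}|^2\le Ce^{-cR/(1+k^2)} .
\]
\end{proposition}

The proof is a finite volume argument in the style of \cite{ASFH}. To keep the constants independent of $k$ we use the Hilbert--Schmidt norm, written $\|\cdot\|$ in this subsection, and a unitary form of an estimate from \cite{AENSS}.

\begin{lemma}\label{lem:weak}
Let $B\subset\Lambda$ and $0<s<1$. If $X,Y$ do not depend on the phases in $B$, then the mean over these phases satisfies
\[
\E_B\|X\one_B\Gamma_\Lambda\one_BY\|^s\le C_s\|X\one_B\|^s\|\one_BY\|^s .
\]
\end{lemma}
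\begin{proof}
By \eqref{eq:res}, $\one_B\Gamma_\Lambda\one_B=Z_B(1-AZ_B)^{-1}$. Multiply $Z_B$ by a uniform phase $w$. It suffices to bound the mean over $w$ of $\|X(1-wA)^{-1}Y\|^s$ for any contraction $A$.

The spectral measure of a unitary dilation of $A$ gives $X(1-wA)^{-1}Y=\int(1-w\xi)^{-1}d\mu(\xi)$ for $|w|<1$. Here $\mu$ is a matrix valued measure on the circle, of total variation at most $\|X\|\|Y\|$ by Cauchy--Schwarz. The Kolmogorov--Smirnov inequality \cite[Ch.~2]{CMR} states that the $H^s$ quasinorm of the Cauchy transform of a scalar measure is at most $C_s$ times its total variation. Apply it to $\langle g,\mu\rangle$, with $g$ a standard complex Gaussian matrix, and average over $g$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:loc}]
Put $t_{a,b}=\one_{\ge b}G_{(a,b)}\one_{\le a}$. Let $f(L)=\E\|t_{0,L}\|^{1/4}$ for $L\ge1$, and $f(L)=1$ for $L\le0$.

\step{Step 1: Ohm's law}
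Let $v$ be $0$ on $(-\infty,0]$, $1$ on $[L,\infty)$, and linear between. After $(0,L)$ is closed, its Dirichlet form is $\|t_{0,L}\|^2$. We have $\sum_a(v_{a+j}-v_a)^2\le j^2/L$ and $\sum_jj^2J_j(k)^2=k^2/2$. Lemma \ref{lem:star} therefore gives
\begin{equation}\label{eq:ohm}
\E\|t_{0,L}\|^2\le k^2/4L .
\end{equation}
Let $d=\lceil A_0(1+k^2)\rceil$, with $A_0$ a large absolute constant. Then $f(L)\le A_0^{-1/8}$ for $L\ge d$, and $f(L)\le d$ for all $L$. A contour shift gives $|J_j(k)|\le e^{2|k|-|j|}$, so
\begin{equation}\label{eq:jump}
\|e_y^*S\one_{<d}\|\le Ce^{-y/4}\qquad(y>2d).
\end{equation}

\step{Step 2: Iteration}
Let $L>3d$ and $X_a=\one_{\ge L}(1+S\Gamma_{(a,L)})$. Splitting a path at its last visit to $(a,y]$ gives
\[
X_a\one_{(a,y]}=t_{y,L}\one_{(a,y]}\Gamma_{(a,L)}\one_{(a,y]}\qquad(a<y<L).
\]
Hence, by Lemma \ref{lem:weak},
\begin{equation}\label{eq:point}
\E_{(a,y]}\|X_ae_y\|^{1/2}\le C\|t_{y,L}\|^{1/2}.
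\end{equation}
For $y\ge L$ we have simply $X_ae_y=e_y$. Splitting at the first visit to $[d,\infty)$ gives $t_{0,L}=X_0t_{0,d}$. With $B=[d,2d]$ and $\Gamma=\Gamma_{(0,L)}$, it follows that
\[
t_{0,L}=t_{2d,L}\one_B\Gamma\one_Bt_{0,d}+t_{2d,L}\one_{(0,d)}\Gamma\one_Bt_{0,d}+\sum_{y>2d}X_0e_y\,e_y^*t_{0,d}.
\]
We bound the $\frac14$-moment of each term.

In the first term the outer factors are independent of each other and of the phases in $B$. Lemma \ref{lem:weak} gives the bound $Cf(d)f(L-2d)$.

In the second, average first over $(0,2d]$. Separate $t_{0,d}$ by Cauchy--Schwarz, and use \eqref{eq:ohm} and Lemma \ref{lem:weak}. The result is at most $Cd\,\|t_{2d,L}\one_{(0,d)}\|^{1/4}$. Now write $t_{2d,L}\one_{(0,d)}=\sum_{y>2d}X_{2d}e_y\,e_y^*S\one_{(0,d)}$, and apply \eqref{eq:jump} and \eqref{eq:point}.

In the third, the formula $G=S+S\Gamma S$, Lemma \ref{lem:weak} and \eqref{eq:jump} give $\E\|e_y^*t_{0,d}\|^{1/2}\le Cd\,e^{-y/8}$. Apply Cauchy--Schwarz to the mean over $(0,y]$, and then \eqref{eq:point}. Altogether,
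\[
f(L)\le CA_0^{-1/8}f(L-2d)+Cd\sum_{y>2d}e^{-y/16}f(L-y).
\]
This implies $f(L)\le e^{3-L/d}$ for all $L\ge d$. Indeed, the bound holds for $d\le L\le3d$. In the induction step $f(L-y)\le d\,e^{3-(L-y)/d}$ for every $y>2d$, and
\[
Ce^2A_0^{-1/8}+Cd^2\sum_{y>2d}e^{y/d-y/16}\le1
\]
when $A_0$ is large.

\step{Step 3: Conclusion}
Use \eqref{eq:res} with $B=\{|N|\ge R\}$, and multiply $Z_B$ by a uniform phase $w$. Then $\one_BGe_0=\sum_jw^jx_j$, where $x_0=\one_BG'e_0$ and $\|x_{j+1}\|\le\|Z_Bx_j\|$. The mean over $w$ of the sum to be estimated is
\[
\sum_j\big(\|x_j\|^2-\|Z_Bx_j\|^2\big)\le\|x_0\|^2 .
\]
By (M) we may replace $G'$ by $G_\Lambda$, where $\Lambda=(-R,R)\setminus\{0\}$. With $I=(-R,0)$,
\[
\one_{\ge R}G_\Lambda e_0=t_{0,R}e_0+t_{0,R}\one_I\Gamma_\Lambda\one_IG_{(0,R)}e_0 .
\]
This vector and $\one_IG_{(0,R)}e_0$ have norm at most $1$. By Lemma \ref{lem:weak},
\[
\E\|\one_{\ge R}G_\Lambda e_0\|^2\le\E\|\one_{\ge R}G_\Lambda e_0\|^{1/4}\le\min\{1,Cf(R)\}\le Ce^{-R/d}.
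\]
The sites $N\le-R$ are handled by reflection.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
For $N\neq0$ we have $\|u_N(\tau)\|^2\le\int_0^\tau|u_N(\tau',0)|^2d\tau'$. Lemma \ref{lem:pl} with $\eta=1/\tau$ gives $\E\|u_N(\tau)\|^2\le C\tau\,\E|G^\circ_{N0}|^2$. Moreover
\[
1-|\zeta_N|^2\ge c\,\tau^{-1}(1+|N|/\nu)^{-3/2}.
\]
Sum over $|N|\ge R$ in blocks of length $1+\kappa^2\le\nu$, using Proposition \ref{prop:loc} and $|k|\le k_*\kappa$. The result is at most $C\tau^2e^{-cR/(1+\kappa^2)}$, uniformly in $M$. Since a probability is at most its square root, Theorem \ref{thm:map} gives the first bound. Taking $R=\lceil\nu\rceil$ gives the second.
\end{proof}

\subsection{Above the border}

Let $U$ be a symmetric unitary matrix on a disjoint union $\cV\cup\cB$, where $\cV$ is finite and contains a site $0$. The matrix $W$ defines a Markov chain. Given $\cB_1\subset\cB$, let $q(a)$ be the probability that the chain started at $a$ first meets $\cB$ in $\cB_1$. This function minimizes $\cD$ among the functions equal to $\one_{\cB_1}$ on $\cB$.

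\begin{proposition}\label{prop:net}
Suppose that $\cG=\sum_{j\ge0}(W|_{\cV})^j$ satisfies $\cG_{ab}\le\delta_{ab}+\gamma$ for all $a,b\in\cV$, where $0<\gamma\le1$. Put $\lambda=\log(3|\cV|/\gamma)$. Let $U^{\rm f}$ be obtained by closing $\cV\setminus\{0\}$. If $\gamma\lambda^{11}\le c$, then
\[
\Big|\E\sum_{b\in\cB_1}|U^{\rm f}_{b0}|^2-q(0)\Big|\le C\gamma\lambda^5\big(1+\cD(q)\big)^{1/2}.
\]
The constants $c,C$ are absolute.
\end{proposition}

The proof is in Appendix \ref{app:net}.

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Take any sequence of admissible parameters with $\nu\to\infty$. Fix $\Omega_3\ne0$, and put
\[
\eta=\nu^{-3/2},\qquad d=\lfloor k^2/\log^{23/2}|k|\rfloor,\qquad\cV=\{-d<N<\nu\}.
\]
Then $|k|\to\infty$ and $\nu+|k|=o(d)$. The probability in the channels $N>\nu$ is the time integral of the flux into them, and the total flux is at most $1$. By Lemma \ref{lem:pl} its mean is at least
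\[
(1-\eta)\sum_{N>\nu}\E|G^\circ_{N0}|^2-e^{-2\eta\tau}.
\]
For $M\ge d$, property (M) lets us set $\zeta=0$ outside $\cV$. By Theorem \ref{thm:map} and Fatou's lemma in $\Omega$, it suffices to show that the resulting sum tends to $1$.

\step{Step 1: A unitary model for the damping}
Let $\rho_N=e^{-\eta L_N}$ on $\cV\setminus\{0\}$ and $\rho_N=1$ elsewhere. Since $\eta L_N=(\nu-N)^{-3/2}$, we have $\sum(1-\rho_N)\le4$. For each $N\in\cV\setminus\{0\}$ add two auxiliary sites $N',N''$. Let $\Sigma$ exchange them, and let $O$ rotate the plane of $e_N,e_{N'}$ so that $Oe_N=\sqrt{\rho_N}e_N+\sqrt{1-\rho_N}e_{N'}$. The matrix $U=O^{\sf T}(S\oplus\Sigma)O$ is symmetric and unitary. For $a,b\in\mathbb Z$,
\[
U_{ab}=\sqrt{\rho_a\rho_b}\,S_{ab},\quad W_{aN'}=\rho_a(1-\rho_N)|S_{aN}|^2,\quad W_{aN''}=(1-\rho_N)\delta_{aN}.
\]
Thus $U^{\rm f}_{N0}=G^\circ_{N0}$ for $N\in\cB_1:=\{N\in\mathbb Z:N>\nu\}$. Use as a trial function the linear interpolation on $[-d,0]$, set to zero on the auxiliary sites. As in \eqref{eq:ohm}, this gives $\cD(q)\le k^2/4d+8$.

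\step{Step 2: The Markov chain}
On $\mathbb Z$ the chain is dominated by the random walk with step law $J_j(k)^2$. The characteristic function of a step is $J_0(2k\sin\frac\theta2)$, and $|J_0(x)|\le(1+cx^2)^{-1/4}$. So the $j$-step probabilities are at most $C|k|^{-1/2}$ for $j=1,2$, and at most $C/(|k|\sqrt j)$ for $j\ge3$.

In particular the walk leaves $\cV$ with probability at least $\frac12$ in every block of $Cd^2/k^2$ steps. Summing over blocks, we may take
\[
\gamma=Cd/k^2=O(\log^{-23/2}|k|),\qquad\lambda=O(\log|k|).
\]
Proposition \ref{prop:net} applies, and its error is $O(\log^{-3/4}|k|)$.

It remains to show that $q(0)\to1$. The chain exits at an auxiliary site with probability $\sum_{a\in\cV}\cG_{0a}\sum_N(W_{aN'}+W_{aN''})\le12\gamma$. The exit position of the free walk has mean zero. Its positive part has mean at most $\nu+4|k|$, because the mean exit time is $O(d)$ and steps longer than $3|k|$ have exponentially small tails. So the chain exits at some $N\le-d$ with probability at most $(\nu+4|k|)/d\to0$.
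\end{proof}

\subsection{The classical atom}

Let $\theta_1,\theta_2,\dots$ be independent uniform angles. Put $\epsilon_0=-\nu$ and $\epsilon_j=\epsilon_{j-1}+k\sin\theta_j$, where $k=k_*\kappa\Omega_3$. Let $j_*$ be the first $j$ with $\epsilon_j>0$. The following is proved in Appendix \ref{app:cl}.

\begin{proposition}\label{prop:cl}
$\displaystyle\liminf_{n\to\infty}P^{\rm cl}_n\ge\mathbb P\Big(\sum_{0\le j<j_*}(\nu/|\epsilon_j|)^{3/2}<\tau\Big)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}(c)]
Here $|k|$ is bounded below. The reflection principle gives $\mathbb P(j_*>j)\le\mathbb P(|\epsilon_j-\epsilon_0|\le\nu+|k|)$. By the central limit theorem, $j_*\le\nu^{2.2}$ with probability tending to $1$.

From any point above $-2|k|$ the walk becomes positive within four steps with probability at least $3^{-4}$. So the mean number of visits to $(-2|k|,0)$ before $j_*$ is bounded. For $\delta\le|k|$, each visit is followed by a landing in $(-\delta,0]$ with probability at most $C\sqrt{\delta/|k|}$, and no other point can be. Take $\delta=\nu^{-0.1}$. With probability tending to $1$, the sum in Proposition \ref{prop:cl} is then at most $\nu^{2.2}\nu^{1.65}<\nu^4$.
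\end{proof}

\section{The Floquet Formulation}\label{sec:floquet}

We now prove Theorem \ref{thm:map}. The main point is that $TK$ converges to the generator of \eqref{eq:map}. Since $K$ is self-adjoint, it is enough to construct approximate solutions. In this section $\varphi=\varphi(n)$, the symbol $o(1)$ refers to $n\to\infty$, and constants may depend on everything that is fixed in this limit.

\subsection{Setting up the problem}

The operator $D_3$ is infinitesimally $H$-bounded, so $K\psi=0$ has a unitary propagator $\mathcal U(t,t')$ preserving $H^2$. Following Howland \cite{Ho}, we realize $K$ as the self-adjoint operator on $L^2(S^1,\frac{dt}{2\pi};L^2(\mathbb R^3))$ such that
\begin{equation}\label{eq:how}
(e^{-it'K}\Psi)(t)=\mathcal U(t,t-t')\Psi(t-t').
\end{equation}
Its domain contains the smooth periodic functions with values in $H^2$.

We represent a function on $\mathbb R^3$ by $r$ times that function. With $D_r=-ih\partial_r$, we then have $H=H_r-h^2\Delta_\Omega/2r^2$, where $H_r=\frac12D_r^2-1/r$. Consider the radial equation
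\begin{equation}\label{eq:rad}
\Big(H_r+\frac{h^2l(l+1)}{2r^2}\Big)f=Ef,\qquad E=h\Big(N-\nu+\frac zT\Big).
\end{equation}
On $e^{-iNt}fY_{lm}$, the expression $TK_0$ acts as multiplication by $z$. We let $z$ range over a fixed finite subset of the upper half plane, and also allow $z=0$ when $(N,l)=(0,\ell)$. Put
\[
\Theta=\sqrt{8r}/h-\nu s(r)+\pi/4,\qquad w_\pm=p^{-1/2}e^{\pm i(\Theta+Ns)} .
\]

\begin{proposition}\label{prop:coul}
For $|N|,l\le h^{-1/10}$, equation \eqref{eq:rad} has a solution $f_{Nlz}$ regular at $0$ and an exponentially decaying solution $g_{Nlz}$ with the following properties.
\begin{enumerate}
\item[(i)] On $[\frac12,3]$, up to errors $O(h(1+N^2+l^2))$,
\[
f=w_++w_-,\qquad g=w_++e^{i\varphi_N+izL_N}w_- .
\]
The last term is absent for $N>\nu$. The errors obey the same bound after applying $D_r$ or $D_r^2$.
\item[(ii)] In $L^2(0,3)$ we have $\|f\|+\|D_rf\|\le C$. In $L^2(\frac12,\infty)$,
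\[
\|g\|\le CT^{1/2},\qquad\|D_rg\|\le CT^{1/4},\qquad\|r^{-1}g\|+\|r^{-1}D_rg\|\le C .
\]
\item[(iii)] For fixed $N,l$, $\ T^{-1}\int_{1/2}^\infty\overline{g_{Nlz}}\,g_{Nlz'}\,dr\to\int_0^{L_N}\overline{e^{iz\sigma}}e^{iz'\sigma}d\sigma$.
\item[(iv)] $f_{0\ell0}=g_{0\ell0}$.
\end{enumerate}
The constants in (i) and (ii) are independent of $N,l$.
\end{proposition}

This is a uniform version of the Coulomb asymptotics used in quantum defect theory. We prove it in Appendix \ref{app:coul}.

Call $v=(v_N)_{N\in\mathbb Z}\in\bigoplus_NL^2((0,L_N)\times S^2)$ \emph{admissible} if
\[
v_N(\sigma,\Omega)=\sum_{l,z}c_{Nlz}\,e^{iz\sigma}Y_{lm}(\Omega),
\]
with $z$ as above. The coefficients may depend on $n$, but must decay faster than any power of $|N|+l$, uniformly in $n$. Fix a smooth cutoff $\chi(r)$, equal to $1$ for $r\le1$ and to $0$ for $r\ge2$. Define
\[
V[v]=\sum_{|N|,\,l\le h^{-1/10}}\ \sum_zc_{Nlz}\,e^{-iNt}g_{Nlz}Y_{lm},\qquad\cJ v=T^{-1/2}(1-\chi)V[v].
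\]
From now on we include the factor $Y_{\ell m}(\Omega)$ in the solution $u$ of \eqref{eq:map}. By Proposition \ref{prop:coul}, with a suitable choice of the phase of $\phi$,
\begin{equation}\label{eq:iso}
\|\cJ v\|=\|v\|+o(1),\qquad\phi=\cJ u(0)+o(1).
\end{equation}

\subsection{Construction of the resolvent}

The outgoing and incoming amplitudes of $v$ are the smooth functions
\[
b(\theta,\Omega)=\sum_Nv_N(0,\Omega)e^{-iN\theta},\qquad a(\theta,\Omega)=\sum_{N<\nu}e^{i\varphi_N}v_N(L_N,\Omega)e^{-iN\theta}.
\]

\begin{proposition}\label{prop:match}
Suppose that $v$ is admissible and $b=e^{ik\cos\theta}a$, where $k=k_*\kappa\Omega_3$. Then there is $\Psi$ in the domain of $K$ such that, in norm,
\[
\Psi=\cJ v+o(1),\qquad TK\Psi=\cJ(-i\partial_\sigma v)+o(1).
\]
\end{proposition}

\begin{proof}
By \eqref{eq:gauges}, $K$ is equivalent up to small errors to $K_0+Q$. Here $Q=\kappa\Omega_3r\cos t$ near the nucleus, and $Q=\kappa\Omega_3r^{-2}\cos t$ away from it.

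\step{Step 1: Dressing the Coulomb waves}
Let $\cM=\alpha+\beta D_r$, where $\alpha,\beta$ depend on $r,\Omega,t$. Using $D_r^2=p^2+2H_r$ and $pp'=-r^{-2}$, we compute
\begin{multline}\label{eq:comm}
(K_0+Q)\cM-\cM K_0=\big[Q\alpha-i(\alpha_t+p^2\beta_r+pp'\beta)\big]\\+\big[Q\beta-i(\beta_t+\alpha_r)\big]D_r+\mathcal R,
\end{multline}
where
\begin{multline*}
\mathcal R=-2i\beta_rH_r+ih^2r^{-3}\beta\Delta_\Omega-\tfrac h2\big(\alpha_{rr}+r^{-2}[\Delta_\Omega,\alpha]\big)\\-\tfrac h2\big(\beta_{rr}+r^{-2}[\Delta_\Omega,\beta]\big)D_r .
\end{multline*}
Both square brackets in \eqref{eq:comm} vanish exactly when $A_\pm=\alpha\pm p\beta$ solve $(\partial_t\pm p\partial_r)A_\pm=-iQA_\pm$. We take $A_\pm=\exp(-i\kappa\Omega_3\Phi(\pm s(r),t))$, where in the two regions
\begin{align*}
\Phi^{\rm in}(\sigma,t)&=\int_0^\sigma\varrho(\sigma')\cos(t-\sigma+\sigma')\,d\sigma',\\
\Phi^{\rm out}(\sigma,t)&=-\int_0^{\pm\infty}\varrho(\sigma+y)^{-2}\cos(t+y)\,dy\qquad(\pm\sigma>0).
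\end{align*}
This defines $\cM^{\rm in}$ and $\cM^{\rm out}$.

As a function of $\pm\sqrt r$, $\Phi^{\rm in}$ is entire and vanishes to fifth order at $0$. Taking even and odd parts shows that the inner $\alpha-1$ and $\beta$ are $r^3$ times smooth functions of $(r,\Omega,t)$.

Integration by parts gives $\partial_\sigma^j\Phi^{\rm out}=O(|\sigma|^{-4/3-j})$. So the outer $\alpha-1$ and $\beta$ are $O(r^{-3/2})$, with all their derivatives.

Now eliminate $H_r$ from $\mathcal R$ by \eqref{eq:rad}, and use Proposition \ref{prop:coul}(ii). We find that $\mathcal R^{\rm in}(fY_{lm})$ on $r\le3$, and $\mathcal R^{\rm out}(gY_{lm})$ on $r\ge\frac12$, have norm $O(h(1+|N|+l^2))$. The last terms in \eqref{eq:gauges} contribute no more than this.

\step{Step 2: Matching}
For a smooth function $d(\theta,\Omega)=\sum d_{Nl}e^{-iN\theta}Y_{lm}$, put $V^{\rm in}=\sum d_{Nl}e^{-iNt}f_{Nlz}Y_{lm}$, with $z=i$ and $|N|,l\le h^{-1/10}$. On $1\le r\le2$ the translation $\cT$ multiplies $e^{\pm i\Theta}$ by $e^{\mp i\kappa\Omega_3p\cos t}+O(h)$. Write $\sigma=\pm s(r)$, $\theta=t-\sigma$, $b_+=b$ and $b_-=a$. Proposition \ref{prop:coul}(i) gives, on this shell,
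\begin{align*}
\mathcal E\cM^{\rm in}V^{\rm in}&=\sum_\pm p^{-1/2}e^{\pm i\Theta}\,e^{i\kappa\Omega_3(\varrho\sin t-\Phi^{\rm in})}\,d(\theta,\Omega)+O(h),\\
\cT\cM^{\rm out}V[v]&=\sum_\pm p^{-1/2}e^{\pm i\Theta}\,e^{-i\kappa\Omega_3(\dot\varrho\cos t+\Phi^{\rm out})}\,b_\pm(\theta,\Omega)+O(h).
\end{align*}
The errors remain $O(h)$ after applying $D_r$. The leading terms agree if $b_\pm=e^{i\kappa\Omega_3\Xi_\pm}d$, where
\[
\Xi_\pm=\varrho(\sigma)\sin t+\dot\varrho(\sigma)\cos t-\Phi^{\rm in}(\sigma,t)+\Phi^{\rm out}(\sigma,t).
\]
The derivative of $\Xi_\pm$ in $\sigma$ at fixed $\theta$ is $(\ddot\varrho+\varrho^{-2})\cos t=0$. Letting $\sigma\to\pm\infty$ and using \eqref{eq:orbit}, we obtain
\[
\Xi_\pm(\theta)=\int_0^{\pm\infty}\dot\varrho(\sigma)\sin(\theta+\sigma)\,d\sigma,\qquad\Xi_+-\Xi_-=k_*\cos\theta .
\]
By hypothesis, $d=e^{-i\kappa\Omega_3\Xi_-}a$ therefore satisfies both matching conditions.

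\step{Step 3: Gluing}
Define
\[
T^{1/2}\Psi=\chi\,\mathcal E\cM^{\rm in}V^{\rm in}+(1-\chi)\,\cT\cM^{\rm out}V[v].
\]
This is smooth in $t$ with values in $H^2$; at the origin we use the factor $r^3$ in $\alpha-1$ and $\beta$. The commutator $[K,\chi]$ is of first order in $D_r$, with bounded coefficients supported in the shell. Also $K_0V^{\rm in}=iT^{-1}V^{\rm in}$ and $TK_0V[v]=V[-i\partial_\sigma v]$. Steps 1 and 2 now give
\[
TK\Psi=T^{-1/2}(1-\chi)\,\cT\cM^{\rm out}V[-i\partial_\sigma v]+O(T^{1/2}h).
\]
The error is $O(h^{1/4})$. By Proposition \ref{prop:coul}(ii), the inner part of $T^{1/2}\Psi$ has norm $O(1)$. For the same reason, removing $\cM^{\rm out}$ and then $\cT$ from an outer part changes it by $O(1)$ and $O(T^{1/4})$ respectively. All these terms are $o(T^{1/2})$.
\end{proof}

The function $\hat u(z)$ of \eqref{eq:uhat}, extended by zero to $N\le-M$, is admissible. Indeed, its incoming amplitude solves a finite linear system. Since $\|Z\|<1$, the solution is smooth in $k$, uniformly in $\varphi$. The formula for $b_N$ in \eqref{eq:uhat} makes sense for all $N$, and we measure the loss at the cutoff by
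\[
\varepsilon_M(z;\varphi)^2=\sum_{N\le-M}L_N^{-1}\|b_N\|^2_{L^2(S^2)} .
\]
This is continuous in $\varphi$. Since $\zeta_N=0$ for $N\le-M$, \eqref{eq:uhat} and Proposition \ref{prop:loc} give
\begin{equation}\label{eq:eps}
\E\,\varepsilon_M^2\le C_z\sum_{N\le-M}|N|^{3/2}e^{-c|N|/(1+\kappa^2)}\longrightarrow0\qquad(M\to\infty).
\end{equation}

\begin{proposition}\label{prop:resolvent}
For fixed $M$ and $\Im z>0$,
\[
\|(TK-z)^{-1}\phi-\cJ\hat u(z)\|\le(1+2/\Im z)\,\varepsilon_M(z;\varphi(n))+o(1).
\]
\end{proposition}
\begin{proof}
Let $v_N=\hat u_N$ for $N>-M$. For $N\le-M$ put
\[
v_N=b_Ne^{iz\sigma}\,\frac{e^{-\sigma}-e^{-L_N}}{1-e^{-L_N}},
\]
so that $v_N(0)=b_N$ and $v_N(L_N)=0$. Then $v$ satisfies the hypotheses of Proposition \ref{prop:match}. Since $L_N\le1$ for these $N$,
\[
\|v-\hat u\|\le\varepsilon_M,\qquad\|(-i\partial_\sigma-z)v-u(0)\|\le2\varepsilon_M .
\]
The claim follows from Proposition \ref{prop:match}, \eqref{eq:iso} and $\|(TK-z)^{-1}\|\le1/\Im z$.
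\end{proof}

\subsection{Time behavior of $\psi$}

\begin{proof}[Proof of Theorem \ref{thm:map}]
Fix $\delta>0$.

\step{Step 1: From the resolvent to the evolution}
For $\tau'<1$ we have $u_0(\tau',\sigma)=u_0(0,\sigma)$ on $\sigma>\tau'$. As the norm does not increase, $\|u(\tau')-u(0)\|\le2\sqrt{\tau'}$ for all $\tau'$. So we can choose $y>0$, independent of $M$ and $\varphi$, such that $u(0)$ is within $\delta$ of
\[
-iy\,\hat u(iy)=y\int_0^\infty e^{-y\tau'}u(\tau')\,d\tau' .
\]
Decaying exponentials span a dense subspace of $L^1(\mathbb R_+)$. Choose a finite sum $\sum c_je^{-y_j\tau'}$ within $\delta$ of $ye^{-y(\tau'-\tau)}\one_{\tau'>\tau}$ in $L^1$. By the semigroup property, the admissible function $v=-i\sum c_j\hat u(iy_j)$ satisfies $\|u(\tau)-v\|\le2\delta$.

The same argument applies to the unitary group of $TK$ at the time $t_\tau/T=\tau+o(1)$. Proposition \ref{prop:resolvent} and \eqref{eq:iso} transfer both approximations, and yield
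\begin{equation}\label{eq:evol}
\|e^{-it_\tau K}\phi-\cJ v\|\le2\delta+C_\delta\varepsilon_M+o(1).
\end{equation}
Here $\varepsilon_M$ is the maximum over the finitely many $z$ used, and $C_\delta$ is independent of $M$.

\step{Step 2: From the Floquet space to the wave function}
The virial theorem gives $\|D\phi\|^2=2h\nu$. Hence $\mathcal U(t,0)\phi=\phi+o(1)$ for $0\le t\le2\pi$. By \eqref{eq:how} and periodicity,
\[
(e^{-it_\tau K}\phi)(t)=\mathcal U(t,0)\,\mathcal U(t_\tau,0)\phi+o(1).
\]
Write $\cJ v=\sum_Ne^{-iNt}\Psi_N$. By Proposition \ref{prop:coul}, the quantities $\|(h^{-1}H+\nu-N)\Psi_N\|$ and $\|D_3\Psi_N\|$ are $O(T^{-1/4})$, with constants decaying rapidly in $N$. So $K\cJ v=o(1)$ uniformly in $t$, and Duhamel's formula gives $(\cJ v)(t)=\mathcal U(t,0)\sum_N\Psi_N+o(1)$. Thus the right side of \eqref{eq:evol} also bounds $\|\mathcal U(t_\tau,0)\phi-\sum_N\Psi_N\|$.

Each $\Psi_N$ concentrates spectrally at photon number $N$, and $\|\Psi_N\|=\|v_N\|+o(1)$. The norms decay rapidly in $N$, uniformly in $n$. No integer lies on $\partial B$, so
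\begin{equation}\label{eq:final}
|P_n(B)-\Pi^M(B;\varphi(n))|\le C\delta+C_\delta\,\varepsilon_M(\varphi(n))+o(1).
\end{equation}

\step{Step 3: Equidistribution}
Since $\nu$ is transcendental, the elements $\nu-N$ are distinct primes of $\mathbb Q[\nu]$. Their square roots are therefore linearly independent over $\mathbb Q(\nu)$. Hence $1$ and the numbers $\sqrt{\nu/(\nu-N)}$, $N\ne0$, are linearly independent over $\mathbb Q$. By Weyl's theorem, the phases $\varphi_N(n)$ with $-M<N<\nu$, $N\ne0$, are jointly equidistributed.

Both $\Pi^M$ and $\varepsilon_M$ are continuous in these phases. Average \eqref{eq:final} over $n$, let $M\to\infty$ using \eqref{eq:eps}, and then let $\delta\to0$. This proves both assertions.
\end{proof}

\section{Concluding Remarks}\label{sec:concl}

We have shown, starting from the Coulomb Schr\"odinger equation, that interference suppresses chaotic ionization, and we have located the field strength at which the suppression ends. The following questions are not settled here.

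\subsection{The order of limits}
We take $n\to\infty$ before $\nu\to\infty$, so the scaled frequency $\omega n^3=n/2\nu$ tends to infinity. At fixed scaled frequency the number of phases grows with $n$, and equidistribution no longer suffices.

\subsection{The exact position of the border}
Parts (a) and (b) of Theorem \ref{thm:main} leave a logarithmic window. We also do not determine the constant in the localization length, for which \cite{CGS} gives a prediction. By Theorem \ref{thm:map}, both are now questions about \eqref{eq:map} alone.

\subsection{Large angular momentum}
With $\ell$ fixed, the orbit is radial on the scale of the interaction zone. For $\ell$ of order $\omega^{-1/3}$ one expects the same map, with $\varrho$ replaced by a parabola. This would require a different matching argument.

\appendix

\section{Proof of Proposition \ref{prop:net}}\label{app:net}

We close the sites in random order and compare with exact Gaussian elimination. This use of matrix martingales follows Kyng and Sachdeva's analysis of randomized Laplacian solvers \cite{KS}. An auxiliary resistor network is also used, for the Anderson model, in \cite{QD}.

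\step{Step 1: Setup}
At a given stage, let $A\ni0$ be the set of sites of $\cV$ still open. Write $U,W,\cD$ for the current objects and $W^0,\cD^0$ for the initial ones. The next site $x$ is uniform among the $j=|A|-1$ sites of $A\setminus\{0\}$. Note that $\sum1/j\le\lambda$.

Freedman's inequality for matrices \cite{Tr} states the following. A Hermitian $d\times d$ martingale starting at $0$, with increments of norm at most $R$ and predictable quadratic variation of norm at most $\sigma^2$, ever reaches norm $y$ with probability at most $2d\exp(-y^2/(2\sigma^2+\frac23Ry))$. For $d\le|\cV|$ this gives:
\begin{quote}
(F) If the increments have norm at most $R$ and conditional second moments at most $R^2/j$, then the norm stays below $10\lambda R$, except with probability $e^{-10\lambda}$.
\end{quote}

Let $\Delta=W'-\E_\zeta W'$, extended by zero to the closed sites, and let $X$ be the sum of the matrices $\Delta$ so far. By Lemma \ref{lem:star}, $1-\E_\zeta W'$ is the Schur complement of $1-W$ obtained by eliminating $x$. By induction,
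\begin{equation}\label{eq:schur}
1-W\ \text{ is the Schur complement of }\ 1-W^0-X\ \text{ onto }A\cup\cB .
\end{equation}
Put $\cL=(1-W^0)|_\cV=\cG^{-1}$ and $Y=\cG^{1/2}X|_\cV\,\cG^{1/2}$. Define
\[
\delta=C_3\lambda^{3/2}\gamma^{1/2},\qquad\epsilon=C_1\lambda\delta,\qquad\varpi=C_2\lambda(\gamma+\epsilon\delta^2).
\]
The absolute constants $C_1,C_2,C_3$ are chosen large, in this order. Then $c$ is chosen so small that $\lambda^3\epsilon=C_1C_3(\gamma\lambda^{11})^{1/2}$ is small. We stop the process as soon as one of the following fails for some $a,b\in A$:
\begin{equation}\label{eq:boot}
\|Y\|\le\epsilon,\qquad p_a:=\sum_{c\in A}W_{ac}^2\le\varpi,\qquad|U_{ab}|\le\delta .
\end{equation}
These hold initially, because $W^0_{ab}\le\gamma$. Before stopping, $|\xi|\le2$ in \eqref{eq:close}. We show that stopping has probability at most $\gamma$.

\step{Step 2: The bound on $Y$}
For bounded real $v$, let $\cD_x(v)=\sum_bW_{xb}(v_b-v_x)^2$. The rows of $\Delta$ sum to zero, so \eqref{eq:close} gives, for $a\in A\setminus\{x\}$,
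\begin{multline*}
(\Delta v)_a=2\Re\Big(\xi U_{ax}\sum_b\overline{U_{ab}}U_{xb}(v_b-v_x)\Big)\\+\big(|\xi|^2-\E_\zeta|\xi|^2\big)W_{ax}\sum_bW_{xb}(v_b-v_x).
\end{multline*}
By unitarity the first sum, as a function of $a$, has squared $\ell^2$ norm at most $\cD_x(v)$. The square of the second sum is at most $\cD_x(v)$. Restricting $\Delta v$ to $\cV$, we get $\|\Delta v\|_2^2\le C\delta^2\cD_x(v)$ and $\|\Delta v\|_1^2\le C\cD_x(v)$. Since $0\le\cG_{ab}-\delta_{ab}\le\gamma\le\delta^2$,
\begin{equation}\label{eq:key}
\|\cG^{1/2}\Delta v\|^2\le C\delta^2\cD_x(v),\qquad\sum_{x\in A}\cD_x(v)\le2\cD(v).
\end{equation}
If $v$ vanishes on $\cB$, then \eqref{eq:schur} and $\|Y\|\le\frac12$ give $\cD(v)\le\langle v,(\cL-X)v\rangle\le2\langle v,\cL v\rangle$. Taking $v=\cG^{1/2}w$ shows that the martingale $Y$ satisfies (F) with $R=C\delta$. This gives the first bound in \eqref{eq:boot}.

\step{Step 3: The bound on $p_a$}
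The Schur complement of $\cL$ onto $A$ is $1-W^{\rm cl}$. Here $W^{\rm cl}_{ab}\le\gamma$ is the probability that the original chain, started at $a$ and killed on $\cB$, next visits $A$ at $b$. Schur complements preserve the inequalities $(1-\epsilon)\cL\le\cL-X\le(1+\epsilon)\cL$. Hence $\|W|_A-W^{\rm cl}\|\le2\epsilon$. The vector $w=(W_{ac})_{c\in A}$ has $\|w\|_1\le1$ and $\|w\|_2\le\delta$, so
\begin{equation}\label{eq:gain}
\langle w,Ww\rangle\le\gamma+2\epsilon\delta^2 .
\end{equation}
Apply the inequality $|\alpha+\beta|^4\le|\alpha|^4+4|\alpha|^2\Re(\bar\alpha\beta)+8|\alpha\beta|^2+3|\beta|^4$ to \eqref{eq:close}. We sum over all $c\in A$, since the extra term $c=x$ is nonnegative. For $x\ne a$ we obtain
\begin{gather*}
p_a'-p_a\le4\Re(\xi U_{ax}y_x)+Q_x,\\
y_x=\sum_{c\in A}U_{xc}\overline{U_{ac}}W_{ac},\qquad Q_x=32\,w_x(Ww)_x+48\,w_x^2p_x .
\end{gather*}
Unitarity gives $\sum_x|y_x|^2\le\delta^4$. Also $0\le Q_x\le C\delta^4$, and \eqref{eq:gain} gives $\sum_xQ_x\le C(\gamma+\epsilon\delta^2)\le C\delta^2$.

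Set the increment to zero once $a$ is chosen. The conditional means of the right side then add up to at most $C\lambda(\gamma+\epsilon\delta^2)$, and its martingale part satisfies (F) with $R=C\delta^3$. Since $p_a\le\gamma$ initially, this gives the second bound.

\step{Step 4: The bound on $U_{ab}$}
Freeze $U_{ab}$ when $a$ or $b$ is chosen. It is then a martingale with increments at most $2\delta^2$. The conditional variances are at most $\frac4j\sum_{x\in A}W_{ax}W_{xb}\le4\varpi/j$. Applying (F) to the real and imaginary parts,
\[
|U_{ab}|\le\sqrt\gamma+C\lambda(\sqrt\varpi+\delta^2)\le C\sqrt{C_2}\,\big(\lambda^{3/2}\sqrt\gamma+(\lambda^3\epsilon)^{1/2}\delta\big)\le\delta .
\]
We have used (F) at most $4|\cV|^2$ times. So stopping has probability at most $e^{-\lambda}\le\gamma$.

\step{Step 5: The exit probability}
Let $y$ be the final value of the stopped vector martingale $\cG^{1/2}(Xq)|_\cV$. By \eqref{eq:key} and Lemma \ref{lem:star},
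\[
\E y=0,\qquad\E\|y\|^2\le C\lambda\delta^2\cD^0(q).
\]
Suppose there is no stopping. The function $\tilde q=q+\cG^{1/2}(1-Y)^{-1}y$ equals $q$ on $\cB$ and solves $(1-W^0-X)\tilde q=0$ on $\cV$. By \eqref{eq:schur},
\[
\sum_{b\in\cB_1}|U^{\rm f}_{b0}|^2=(1-|U^{\rm f}_{00}|^2)\,\tilde q(0),\qquad\tilde q(0)=q(0)+\langle\cG^{1/2}e_0,y\rangle+O(\epsilon\|y\|).
\]
Take expectations, using Cauchy--Schwarz on the stopping event. The total error is at most $C\delta^2+C(\epsilon+\sqrt\gamma)\,\delta\,(\lambda\cD^0(q))^{1/2}$, which proves the proposition. \qed

\section{Proof of Proposition \ref{prop:coul}}\label{app:coul}

\step{Step 1: Exact solutions for $l=0$}
Let $q=\sqrt{-2E}$ with $\Re q>0$, and $\mathsf n=1/hq$. Note that $q\to0$ uniformly. Off the segment $[-iq,iq]$ define
\[
\vartheta(\xi)=\int_{-1}^1\frac{dy}{\xi-iqy},\qquad\text{so that}\quad e^{i\vartheta/h}=\Big(\frac{\xi+iq}{\xi-iq}\Big)^{\mathsf n},\quad\vartheta'=-\frac2{\xi^2+q^2}.
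\]
Put
\[
F_\pm(r)=\pm\frac r{\sqrt{2\pi h}}\int_{\gamma_\pm}e^{i(r\xi+\vartheta(\xi))/h}d\xi .
\]
The contour $\gamma_\pm$ runs straight down from $-iq$ for a length $\frac1{10}$. It continues through the lower half of the disc $|\xi|<p$ to $\pm p$, and then outside this disc, in the upper half plane, to $i\infty$.

Substituting $F_\pm$ into \eqref{eq:rad} gives a multiple of $\int\partial_\xi[(\xi^2+q^2)e^{i(r\xi+\vartheta)/h}]\,d\xi$. This vanishes because $\Re\mathsf n>0$. So $F_\pm$ are solutions.

The sum $f=F_++F_-$ is $r$ times an integral over a bounded loop, hence is regular at $0$. Next deform $\gamma_\pm$ onto the two sides of the segment, where $(\xi+iq)/(\xi-iq)$ has argument $\pm\pi$. In $g=F_++e^{2\pi i\mathsf n}F_-$ the contributions from $[-iq,iq/2]$ cancel. The remaining contours lie in $\Im\xi\ge\frac12\Re q$, so $g$ decays exponentially.

For $N<\nu$ we have $2\pi\mathsf n=2\pi n\sqrt{\nu/(\nu-N-z/T)}=\varphi_N+zL_N+O(1/T)$. For $N>\nu$ we have $\Im\mathsf n\ge cn/\sqrt N$, so $e^{2\pi i\mathsf n}=O(h)$. For $N=z=0$ we have $\mathsf n=n$, and $f=g$.

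\step{Step 2: Asymptotics}
Let $\frac12\le r\le3$. On the first piece of the contour, $\xi=-iq-i\lambda$ and
\[
\Im\vartheta\ge\int_{-1}^1\frac{\lambda\,dy}{(\lambda+|q|(1+y))^2}=\frac2{\lambda+2|q|}.
\]
So this piece contributes $O(e^{-1/h})$. On the rest, $\vartheta=2/\xi+4E/3\xi^3+O(E^2)$ is analytic in $E$. At $E=0$, the quantity $\Im(r\xi+\vartheta)=(r-2/|\xi|^2)\Im\xi$ is positive on the contour except at the nondegenerate saddle $\pm p$.

The saddle point method therefore applies uniformly in $r$ and in small complex $E$. The critical values are $\pm(\sqrt{8r}+Es(r)+O(E^2))$, and the second derivatives are $\pm4/p^3+O(E)$. Hence $F_\pm=w_\pm+O(h(1+N^2))$. The same holds after applying $D_r$, and after applying $D_r^2$ by \eqref{eq:rad}.

The ladder operator $1+h^2l\partial_r-h^2l^2/r$ maps solutions with angular momentum $l-1$ to solutions with angular momentum $l$ and the same energy. It preserves regularity and decay. On $[\frac12,3]$ it changes the pair $(f,D_rf)$ by a relative amount $O(hl)$. Applying these operators successively proves (i) and (iv).

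\step{Step 3: Inner products}
Let $g,\tilde g$ be the decaying solutions for $z,z'$, and let $\zeta,\tilde\zeta$ be their coefficients of $w_-$. Green's identity and (i) give
\[
\frac{z'-\bar z}T\int_{1/2}^\infty\bar g\tilde g\,dr=\frac i2\big(\bar gD_r\tilde g+\overline{D_rg}\,\tilde g\big)\big|_{r=1/2}=i(1-\bar\zeta\tilde\zeta)+o(1).
\]
This proves (iii) and $\|g\|^2\le CT$, except when $z=z'=0$. In that case $N=0$. The construction is then valid and analytic for all $|z'|\le1$, and we apply Cauchy's formula on $|z'|=1$.

\step{Step 4: The remaining bounds}
Let $V=2/r+2\Re E-h^2l(l+1)/r^2$. For a solution $w$ put $e=|D_rw|^2+V|w|^2$ and $j=h^2\Re(\bar ww')$. Since $\Im E=O(h/T)$,
\begin{equation}\label{eq:energy}
e'=V'|w|^2+O(T^{-1}|w||D_rw|),\qquad j'=|D_rw|^2-V|w|^2 .
\end{equation}
On $(0,3)$ these give $(re-j)'=(2/r+4\Re E)|w|^2+O(T^{-1}|w||D_rw|)$. Take $w=f$, and integrate this identity and the one for $j'$. The boundary terms are bounded by (i), and we obtain $\int_0^3(r^{-1}|f|^2+|D_rf|^2)\,dr\le C$.

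On $(\frac12,\infty)$ we have $V'\le-r^{-2}$. Integrating \eqref{eq:energy} with $w=g$ gives
\begin{gather*}
\|r^{-1}g\|^2\le C+CT^{-1}\|g\|\|D_rg\|,\\
\|D_rg\|^2\le C+2\|g\|\|r^{-1}g\|+2|E|\|g\|^2 .
\end{gather*}
The second inequality gives $\|D_rg\|^2\le CT$, and the first then gives $\|r^{-1}g\|\le C$. Since $|E|T\le CT^{1/2}$, the second now improves to $\|D_rg\|^2\le CT^{1/2}$. Finally, integrating $r^{-2}j'$ bounds $\|r^{-1}D_rg\|$. \qed

\section{Proof of Proposition \ref{prop:cl}}\label{app:cl}

In the units of Section \ref{sec:gauge}, Newton's equation is $\ddot x=-x/|x|^3-\kappa h\cos t\,e_3$. The variable $y=x-\kappa h\cos t\,e_3$ obeys Kepler's equation with an extra force, whose $j$-th derivatives in $y$ are $O(h|y|^{-3-j})$ for $|y|\ge1$.

We describe $(y,\dot y)$ by its osculating elements: the energy $h\epsilon$, the angular momentum $\mathbf L$, the unit vector $\Omega$ opposite to the Runge--Lenz vector, and the time $\theta$ of a chosen perihelion. Below, $\epsilon$ is bounded and $\mathbf L=o(1)$, so the eccentricity is close to $1$. The elements are then smooth coordinates away from $y=0$, also on radial and parabolic orbits.

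\step{Step 1: Away from the nucleus}
Let $\sigma=t-\theta$ satisfy $s_0\le|\sigma|\le CT$, with $s_0$ large. Suppose that $t$ lies between the two neighbouring perihelia, if these exist, and at least $cT$ from each. Put $\rho=|\sigma|^{2/3}$, so that $h\rho\le C$.

Kepler's scaling divides lengths by $\rho$ and times by $\rho^{3/2}$. It brings the orbit into a compact set of data with $y\ne0$. Hence $|y|\asymp\rho$, and the gradients of $h\epsilon,\mathbf L,\Omega,\theta$ with respect to $\dot y$ are of order $\rho^{-1/2},\rho,\rho^{1/2},\rho^2$ respectively. The extra force is $O(h\rho^{-3})$, so
\begin{equation}\label{eq:osc}
|\dot\epsilon|+|\dot\theta|\le C|\sigma|^{-4/3},\qquad|\dot{\mathbf L}|+|\dot\Omega|\le Ch|\sigma|^{-4/3}.
\end{equation}
Under the scaling, derivatives in $\epsilon,\mathbf L,\Omega,\theta$ at fixed $t$ acquire the bounded factors $h\rho,\rho^{-1/2},1,|\sigma|^{-1}$. So \eqref{eq:osc} also holds for the first derivatives of the vector field. By Gronwall's inequality, this part of the motion changes $(\epsilon,\theta)$ by $O(s_0^{-1/3})$ and $(\mathbf L,\Omega)$ by $O(h)$, in the $C^1$ sense.

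\step{Step 2: One passage}
Fix times $t_\pm$ within $2\pi$ of $\theta\pm s_0$. By the Kustaanheimo--Stiefel regularization \cite{SS}, the flow from $t_-$ to $t_+$ is smooth in $h$ and in $(h\epsilon,\mathbf L,\Omega,\theta)$. At $h=0$ it preserves the elements. We evaluate the first order change of energy on the radial parabolic orbit. It shows that $\epsilon$ changes, in the limit, by
\[
-\kappa\Omega_3\int_{t_-}^{t_+}\dot\varrho(t-\theta)\cos t\,dt+\kappa\Omega_3\Big[\dot\varrho(t-\theta)\sin t-\frac{\cos t}{\varrho(t-\theta)^2}\Big]_{t_-}^{t_+}.
\]
By \eqref{eq:orbit}, this is $k\sin\theta+O(s_0^{-1/3})$, in $C^1$ as a function of $\theta$.

Call an arc of data \emph{flat} if it is parametrized by $\theta$ over one period $2\pi$, if $\mathbf L=o(1)$, and if $\epsilon,\mathbf L,\Omega$ have derivatives $o(1)$. Combine the above with Step 1, letting $h\to0$ and then $s_0\to\infty$. On a flat arc, the whole approach to the nucleus and departure from it produce
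\begin{equation}\label{eq:kick}
\epsilon^+=\epsilon+k\sin\theta+o(1),\qquad(\mathbf L,\Omega,\theta)^+=(\mathbf L,\Omega,\theta)+o(1),
\end{equation}
with errors small in $C^1$.

If $\epsilon^+\ge\delta>0$, Step 1 shows that the energy stays positive until the pulse ends. If $\epsilon^+\le-\delta$, we change to the next perihelion, at a time common to the arc and about $cT$ after $\theta$. The new perihelion time is $\theta'=\theta^++T(\nu/|\epsilon^+|)^{3/2}$. Therefore
\begin{equation}\label{eq:stretch}
\frac{d\theta'}{d\theta}=\tfrac32\,T\nu^{3/2}|\epsilon^+|^{-5/2}\big(k\cos\theta+o(1)\big).
\end{equation}

\step{Step 3: Independence of the phases}
The first unperturbed perihelion time is uniform on $(0,T)$. Discard the values within $\delta T$ of the ends. By the scaling in Step 1, the initial elements of $y$ and of $x$ differ by $o(1)$ in $C^1$. Up to probability $o(1)$, the remaining data thus split into flat arcs, on each of which the conditional density of $\theta$ is $(1+o(1))/2\pi$.

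Take such an arc, and discard the points where $|\cos\theta|<\delta$ or $|\epsilon^+|<\delta$. Their probability tends to zero with $\delta$. On the part with $\epsilon^+\le-\delta$, the derivative \eqref{eq:stretch} has size comparable to $T$. Cut this part into subarcs on which $\theta'$ covers one period; the leftover pieces have probability $o(1)$.

On each subarc $\theta$ varies by $O(1/T)$, so \eqref{eq:stretch} is constant up to a factor $1+o(1)$. By \eqref{eq:kick}, the subarc is again flat, and $\theta'$ has conditional density $(1+o(1))/2\pi$ on it. Thus $\theta'$ modulo $2\pi$ is asymptotically uniform and independent of all earlier phases.

Repeat this a fixed number $j_0$ of times, and let $n\to\infty$ and then $\delta\to0$. The energies after the successive passages, stopped when they become positive, converge in law to $\epsilon_1,\dots,\epsilon_{\min(j_0,j_*)}$. The $j$-th passage occurs before the time $T\sum_{i<j}(\nu/|\epsilon_i|)^{3/2}+o(T)$.

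On the event of the proposition, with $j_*\le j_0$, the electron is therefore far from the nucleus at time $t_\tau$. There the Kepler energies of $x$ and $y$ differ by $o(h)$, so the final energy is positive. Letting $j_0\to\infty$ completes the proof. \qed

\end{document}
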